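\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\IP}{{\rm IP}}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathbb B}
\newcommand{\bx}{\mathbf x}
\newcommand{\dbar}{\overline\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\title[A secondary term for periodic points]{A secondary term in the count of periodic points for meromorphic self-maps of Fujiki varieties}
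\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a dominant meromorphic self-map of a $k$-dimensional Fujiki variety whose topological degree $d_t$ exceeds its other dynamical degrees. We show that $f$ has $d_t^n\prod_j|1-\lambda_j^{-n}|^2$ isolated periodic points of period $n$, up to an error whose exponential rate is strictly below $\sqrt{d_td_{k-1}}$. Here the $\lambda_j$ are the eigenvalues of $f$ on holomorphic one-forms. The rate is the optimal one, $d_{k-1}$, for the upper bound in all cases. It is $d_{k-1}$ for the lower bound too when quasi-plurisubharmonic functions have all their moments with respect to the equilibrium measure, in particular when $f$ is holomorphic. This answers a question of Dinh and Zhong and gives the sharp error exponent in a conjecture of Shou-Wu Zhang.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

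Counting periodic points and locating them is a basic problem in complex dynamics. Consider a meromorphic self-map of a compact K\"ahler manifold whose topological degree $d_t$ exceeds the other dynamical degrees. Dinh, Nguy\^en and Truong \cite{DNT15} showed that it has $d_t^n(1+o(1))$ isolated points of period $n$ and that they are equidistributed; for endomorphisms of $\mathbb P^k$ this goes back to Briend and Duval \cite{BD99}. Dinh and Zhong \cite[Theorem 1.1]{DZ} carried the count over to \textit{Fujiki varieties}, the compact complex varieties bimeromorphic to a K\"ahler manifold. They asked in \cite[Problem 1.7]{DZ} whether the error is $O(\delta^n)$ for some $\delta<d_t$. For endomorphisms of $\mathbb P^k$, exponential equidistribution was proved by de Th\'elin, Dinh and Kaufmann \cite{DDK}, and explicit rates were found in dimension one by Gauthier and Vigny \cite{GV} and on $\mathbb P^2$ over number fields by Yap \cite{Yap}. See \cite{Li,LZ} for recent work on other classes of maps.

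Multiplication by $\lambda$ on an elliptic curve has $|\lambda^n-1|^2$ points of period $n$. So the difference between the count and $d_t^n$ can be as large as $(d_td_{k-1})^{n/2}$. In this paper we determine what happens below this square-root threshold.

Let $f\colon X\to X$ be a dominant meromorphic map of a Fujiki variety of dimension $k$. Let $\pi\colon\widetilde X\to X$ be a modification from a compact K\"ahler manifold, and $\widetilde f$ the induced map. The dynamical degrees $d_0,\dots,d_k=d_t$ of $f$ are those of $\widetilde f$. We assume that $f$ has a \textit{dominant topological degree}, i.e., $d_t>d_{k-1}$. Let $\lambda_j$ be the eigenvalues of $\widetilde f^*$ on $H^{1,0}(\widetilde X)$, repeated with multiplicity, and let $\mu$ be the equilibrium measure of $\widetilde f$. Define
\[
\alpha(f):=\sup\{\alpha\geq 1:\ \text{all quasi-psh functions on $\widetilde X$ belong to }L^\alpha(\mu)\}\in[1,\infty],
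\]
\[
L_n:=d_t^n\prod_j|1-\lambda_j^{-n}|^2,\qquad
\theta(f):=d_{k-1}\Big(\frac{d_t}{d_{k-1}}\Big)^{1/(1+\alpha(f))}.
\]
None of these quantities depends on $\widetilde X$. Our first main theorem is the following (see Notation \ref{n:periodic}).

\begin{theorem}\label{t:main1}
Let $f\colon X\to X$ be a dominant meromorphic map of a Fujiki variety with a dominant topological degree, and $Y$ a proper analytic subset containing the indeterminacy set $I_f$. For all $\theta>\theta(f)$ and $\delta>d_{k-1}$ there is $C>0$ such that
\[
-C\theta^n\ \leq\ \#\IP_n^0(X\setminus Y,f)-L_n\ \leq\ C\delta^n\qquad\text{for all }n\geq1.
\]
The exponent $\theta(f)$ has the following properties.
\begin{enumerate}
\item In all cases,
\[
d_{k-1}\leq\theta(f)\leq\exp\Big(\frac{2\log d_t\,\log d_{k-1}}{\log d_t+\log d_{k-1}}\Big)<\sqrt{d_td_{k-1}}.
\]
\item We have $\theta(f)=d_{k-1}$ if $f$ is holomorphic. More generally, this holds if all the iterated preimages of some nonempty open set lie in one compact subset of $X\setminus I_f$.
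\end{enumerate}
\end{theorem}

\begin{remark}[The secondary term and sharpness]
We will see that $|\lambda_j|^2\geq d_t/d_{k-1}$. Hence
\begin{equation}\label{e:Ln}
L_n=d_t^n-2\re\sum_j(d_t/\lambda_j)^n+O(d_{k-1}^n).
\end{equation}
So $\#\IP_n^0(X\setminus Y,f)-d_t^n$ has exponential growth rate $\sqrt{d_td_{k-1}}$ if and only if $|\lambda_j|^2=d_t/d_{k-1}$ for some $j$. For rational maps of $\mathbb P^k$ the rate is always strictly smaller.

The exponent $d_{k-1}$ cannot be lowered. The map $[z_0^q:\dots:z_k^q]$ has $q^{kn}+q^{(k-1)n}+\dots+1$ points of period $n$, and exactly $q^{kn}$ of them lie outside a given coordinate hyperplane. Thus no main term independent of $Y$ gives an error $o(d_{k-1}^n)$.
\end{remark}

The holomorphic case gives the sharp error exponent in Zhang's conjecture \cite[Conjecture 1.2.2]{Zha06}, whose main term was established in \cite[Corollary 1.3]{DZ}.

\begin{corollary}\label{c:swz}
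Let $f$ be a holomorphic self-map of a compact K\"ahler variety $X$ of dimension $k$, possibly singular, with $f^*[\omega]=q[\omega]$ for a K\"ahler class $[\omega]$ and an integer $q>1$. Then $|\lambda_j|=\sqrt q$ for all $j$, and for every $\epsilon>0$,
\[
\#\{x\in X: f^n(x)=x\}=q^{kn}\prod_j|1-\lambda_j^{-n}|^2+O\big((q^{k-1}+\epsilon)^n\big).
\]
\end{corollary}

Our second main theorem describes the nature and the distribution of the points to the same precision.

\begin{theorem}\label{t:main2}
In the setting of Theorem \ref{t:main1}, let $P_n=\IP_n^0(X\setminus Y,f)$ and $\theta>\theta(f)$. All but $O(\theta^n)$ points of $P_n$ are smooth points of $X$ and are repelling. For every smooth function $\psi$ on $X$,
\[
\frac1{\#P_n}\sum_{x\in P_n}\psi(x)=\int\psi\,d(\pi_*\mu)+O\big((\theta/d_t)^n\big).
\]
If $X$ is a compact K\"ahler manifold, these assertions and the estimate of Theorem \ref{t:main1} also hold for $\widetilde\IP_n(f)$, where multiplicities are counted.
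\end{theorem}

\begin{remark}[Strategy towards the proofs]
The upper bound comes from intersection theory on the blowup of the diagonal, a method also used in \cite{Li}. For the lower bound we count fixed points of contracting inverse branches. A given ball may lose a positive proportion of its branches. However, a periodic orbit can be captured at any of its points, and few orbits are lost at all of them. We attach to the points of an orbit smooth weights modelled on Kac's return time formula \cite{Kac}, with average at most $1$. The weighted count is a mollified trace in the sense of Atiyah and Bott \cite{AB}, and we evaluate it through the action of $f$ on functions and on $(1,0)$-forms.

Counting lost branches by the mass of a current is a method of Briend--Duval and Dinh--Sibony, see \cite{BD01} and \cite[Section 3]{DNT15}. Cutting an exceptional orbit into consecutive rare pieces is inspired by the work of Hofbauer--Keller \cite{HK} and Buzzi \cite{Buz} on zeta functions.
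\end{remark}

We do not reach the optimal lower bound for every meromorphic map. The only loss occurs in Lemma \ref{l:norm}(2), where we cannot exclude that the lost branches end extremely close to the poles of a quasi-psh function.

\begin{problem}
When $\alpha(f)<\infty$, does Theorem \ref{t:main1} still hold for all $\theta>d_{k-1}$?
\end{problem}

Section \ref{s:pre} collects the potential theory that we need, Section \ref{s:weights} constructs the weights, and Section \ref{s:proofs} contains the proofs of the statements above.

\begin{notation}\label{n:periodic}
We follow \cite{DZ}. A point $x$ is an \textit{isolated periodic point of period $n$} if $(x,x)$ is isolated in $\Gamma_n\cap\Delta$, where $\Gamma_n$ is the graph of $f^n$ and $\Delta$ is the diagonal. The period need not be minimal. The set $\IP_n^0(X\setminus Y,f)$ consists of those points whose orbit is well defined and avoids $Y$. When $X$ is smooth, $\widetilde\IP_n(f)$ denotes all the isolated periodic points of period $n$, each repeated according to its intersection multiplicity.
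\end{notation}

\section{Preliminary}\label{s:pre}

From now until Subsection \ref{sub:end}, $(X,\omega)$ is a compact K\"ahler manifold, $d:=d_t$, and $Y$ is a proper analytic subset. The letters $C,c$ denote positive constants which do not depend on the number of iterates or on the inverse branch under consideration. We refer to \cite{Dem} for currents and psh functions.

Put $\deg_p(f^n)=\int (f^n)^*\omega^p\wedge\omega^{k-p}$. Then $d_p=\lim\deg_p(f^n)^{1/n}$, and $p\mapsto\log d_p$ is concave. Fix $\delta\in(d_{k-1},d)$ different from all the $d/|\lambda_j|$, and fix $\varepsilon>0$ such that
\begin{equation}\label{e:deg}
\deg_p(f^n)\leq C\delta^ne^{-3\varepsilon n}\qquad(0\leq p\leq k-1).
\end{equation}
On functions and forms, $\Lambda^n:=(f^n)_*$ is the sum of the pullbacks by the $d^n$ local inverse branches of $f^n$. It sends smooth forms to $L^1$ forms, and on smooth forms it commutes with $\dbar$. For a positive closed $(1,1)$-current $T$ we have $\|(f^n)_*T\|\leq C\deg_{k-1}(f^n)\|T\|$; see \cite[Section 2]{DNT15}.

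\begin{definition}
Let $\V$ be the convex set of functions $v\geq1$ such that $-v$ is $\omega$-psh and $\int v\,\omega^k\leq c_0$. The constant $c_0$ is chosen so that $\V$ contains $-u$ for every $\omega$-psh function $u$ with $\max u=-1$.
\end{definition}

For each proper analytic set $Z$ there is $v_Z\in\V$ with $v_Z\geq-c\log\operatorname{dist}(\cdot,Z)$. Write $\mu(\varphi)=\int\varphi\,d\mu$. We use the following properties of $\mu$ from \cite{DS06,Gue}:
\[
\mu(\Lambda\varphi)=d\,\mu(\varphi),\qquad \sup_{v\in\V}\mu(v)<\infty.
\]
Sets negligible for $\omega^k+\mu$ are preserved by $f$ and by its inverse branches, and they include the pluripolar sets. We ignore such sets in pointwise inequalities.

A function is \textit{dsh} if it is a difference of quasi-psh functions. Suppose $dd^c\varphi=T^+-T^-$ with $T^\pm$ positive closed of mass at most $1$. Then $\varphi$ is a constant plus $C(v^+-v^-)$ with $v^\pm\in\V$, so $|\varphi-\mu(\varphi)|\leq Cv$ for some $v\in\V$. Since modifications push dsh functions forward to dsh functions, this shows that $\alpha(f)$ does not depend on the model. Applied to $\Lambda^n\varphi$, it gives the following. If $\varphi\in\V$, or $\varphi$ is a difference of two elements of $\V$, or $\|\varphi\|_{\mathcal C^2}\leq1$, then
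\begin{equation}\label{e:dsh}
|\Lambda^n\varphi-d^n\mu(\varphi)|\leq C\delta^nv'\quad\text{for some }v'\in\V.
\end{equation}
This applies to $(v-b)^+=v-\min(v,b)$ for $v\in\V$ and $b\geq1$. Put $\tau(b):=\sup_{v\in\V}\mu((v-b)^+)$.

\begin{lemma}\label{l:alpha}
\begin{enumerate}
\item If $1\leq\alpha<\alpha(f)$, then $\tau(b)\leq Cb^{1-\alpha}$. Conversely, such a bound implies $\alpha(f)\geq\alpha$.
\item We have $\alpha(f)\geq\log d/\log d_{k-1}>1$, where the quotient is $\infty$ if $d_{k-1}=1$.
\item If $f$ is induced by a map $f_0$ of a Fujiki variety $X_0$ satisfying the hypothesis of Theorem \ref{t:main1}(2), then $\alpha(f)=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The numbers $\mu(v^\alpha)$ are bounded on $\V$, since otherwise a suitable series $\sum2^{-j}v_j$ would not lie in $L^\alpha(\mu)$. Now use $(v-b)^+\leq v^\alpha b^{1-\alpha}$. The converse follows from $\mu\{v\geq2b\}\leq\tau(b)/b$.

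(2) By \eqref{e:dsh}, $\Lambda^jv\leq C_1d^j+C_1\delta^jv'$ with $C_1\geq2$ independent of $j$. Also $\Lambda^j(v-b)^+\leq(\Lambda^jv-b)^+$. Integrating against $\mu$, we get
\[
\tau(C_1d^j+C_1\delta^jb)\leq C_1(\delta/d)^j\tau(b).
\]
Fix $j$ large and iterate this inequality. It gives $\tau(b)\leq Cb^{1-\alpha_j}$ with $\alpha_j=\log d^j/\log(C_1\delta^j)$. Let $j\to\infty$ and then $\delta\to d_{k-1}$.

(3) Let $\omega_0$ be a Hermitian form on $X_0$. On the compact set of the hypothesis, $f_0^*\omega_0\leq L\omega_0$ for some $L\geq 1$. Take a smooth probability measure $\nu$ supported in a small part of the given open set, over which $X\to X_0$ is an isomorphism. The pullback of $\omega_0$ to $X$ is at most $C\omega$, so $(f^j)^*\nu\leq CL^{kj}\omega^k$. Integrate \eqref{e:dsh} for $\varphi=(v-b)^+$ against $\nu$, and use Skoda's uniform estimate $\int e^{cv}\omega^k\leq C$. We obtain $\tau(b)\leq CL^{kj}e^{-cb}+C(\delta/d)^j$. Taking for $j$ the integer part of a small multiple of $b$, we see that $\tau$ decays exponentially.
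\end{proof}

Fix $\alpha\in(1,\alpha(f))$ and set
\[
\beta:=\frac{\alpha}{1+\alpha}\in\Big(\frac12,1\Big),\qquad\theta_0:=d^{1-\beta}\delta^\beta.
\]
Given $\theta>\theta(f)$, we may choose $\delta$ and $\alpha$ so that $\theta_0<\theta$. We do so, and we fix $\theta_1\in(\theta_0,\theta)$. For a Borel function $\varphi$, let $[\varphi]$ be the infimum of the $t$ such that $|\varphi|\leq tv^\beta$ for some $v\in\V$. This is a norm, because $\V$ is convex and $t\mapsto t^\beta$ is concave.

Let $p_1,p_2\colon\widehat\Gamma\to X$ be the projections from a K\"ahler resolution of the graph of $f$, with $p_1$ an isomorphism over $X\setminus I_f$. Choose a proper analytic set $\Sigma$ containing $Y$, $I_f$, $p_2(p_1^{-1}(I_f))$ and the critical values of $p_2$, and put $U=X\setminus\Sigma$. A holomorphic map $g$ from a ball to $U$ has exactly $d$ \textit{lifts}, i.e., holomorphic maps $g'$ to $X\setminus I_f$ with $f\circ g'=g$.

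\begin{definition}[Chains]
A \textit{chain} of length $l$ is a sequence $\bx=(x_0,\dots,x_l)$ in $U$ with $f(x_{j+1})=x_j$. We call $x_0$ its origin and write $\sigma\bx=(x_1,\dots,x_l)$. Outside a proper analytic set $\Sigma_l$, each point is the origin of $d^l$ chains of length $l$. For a Borel set $G$ of such chains, put
\[
\Lambda_G\varphi(x):=\sum_{\bx\in G,\ x_0=x}\varphi(x_l).
\]
\end{definition}

\begin{lemma}\label{l:norm}
The following hold with a constant $C$ independent of $l,G,c,Z$.
\begin{enumerate}
\item $[\Lambda^l\varphi]\leq Cd^l[\varphi]$.
\item If each point is the origin of at most $c\delta^l$ chains of $G$, where $c\geq1$, then $[\Lambda_G\varphi]\leq Cc\,\theta_0^l[\varphi]$.
\item Each proper analytic set $Z$ has an open neighborhood $V$, depending on $l$, such that $[\mathbf 1_V\Lambda^l\varphi]\leq C\theta_0^l[\varphi]$.
\end{enumerate}
\end{lemma}

\begin{proof}
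It is enough to treat $\varphi=v^\beta$. By H\"older's inequality and \eqref{e:dsh},
\[
\Lambda^l(v^\beta)\leq d^{l(1-\beta)}(\Lambda^lv)^\beta\leq Cd^{l(1-\beta)}(d^l+\delta^lv')^\beta.
\]
This gives (1), and also (3) with $V=\{v_Z>(d/\delta)^l\}$. For (2), take $b=(d/\delta)^{l/\alpha}$. By \eqref{e:dsh} and Lemma \ref{l:alpha},
\[
\Lambda_Gv\leq c\delta^lb+\Lambda^l(v-b)^+\leq c\delta^lb+Cd^lb^{1-\alpha}+C\delta^lv'\leq Cc\,\delta^lb\,v'.
\]
H\"older's inequality gives $\Lambda_G(v^\beta)\leq Cc\,\delta^lb^\beta v'^\beta$, and $\delta^lb^\beta=\theta_0^l$.
\end{proof}

We turn to one-forms. Let $A=f^*$ act on $H^{1,0}(X)$. Every inverse branch $g$ of $f^n$ satisfies $g^*e=A^{-n}e$ for $e\in H^{1,0}(X)$. In particular $\Lambda=dA^{-1}$ on this space. Put $T_n=\Lambda^n\omega$, and write $T(\xi)$ for the value of the Hermitian form of $T$ at a vector $\xi$. If $\gamma$ is a smooth $(1,0)$-form with $\|\gamma\|_{\mathcal C^1}\leq1$, the Cauchy--Schwarz inequality gives
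\begin{equation}\label{e:CS}
|\Lambda^n\gamma(\xi)|^2\leq Cd^nT_n(\xi),\qquad|\dbar\Lambda^n\gamma(\xi,\overline\zeta)|^2\leq CT_n(\xi)T_n(\zeta).
\end{equation}
The first inequality yields $\|A^{-n}\|\leq C(\delta/d)^{n/2}$. Hence $|\lambda_j|^2\geq d/d_{k-1}$, which proves \eqref{e:Ln}. Let $\E\subset H^{1,0}(X)$ be the sum of the generalized eigenspaces of $\Lambda$ for the eigenvalues of modulus greater than $\delta$.

\begin{lemma}\label{l:Pi}
There is a linear map $\Pi$ from smooth $(1,0)$-forms to $\E$ such that
\[
\|\Pi\gamma\|\leq C\|\gamma\|_{\mathcal C^1},\qquad\|\Lambda^n\gamma-\Lambda^n\Pi\gamma\|_{L^1}\leq C\delta^n\|\gamma\|_{\mathcal C^1}.
\]
Moreover, $\Pi(\varphi e)=\mu(\varphi)e$ for $e\in\E$ and $\varphi$ smooth.
\end{lemma}

\begin{proof}
Let $\|\gamma\|_{\mathcal C^1}\leq1$, and let $\widehat\gamma_n$ be the pushforward of $\gamma$ by $p_1^{-1}\circ f^n$. This is an $L^1$ form on $\widehat\Gamma$. As in \eqref{e:CS}, $\|\dbar\widehat\gamma_n\|_{L^1}\leq C\|p_1^*T_n\|\leq C\delta^n$. The operator $\dbar^*$ composed with the Green operator has order $-1$, so it is bounded on $L^1$. Thus $\widehat\gamma_n$ is within $L^1$ distance $C\delta^n$ of its harmonic projection, which has the form $p_1^*e_n$ with $e_n\in H^{1,0}(X)$. Pushing forward by $p_1$ and by $p_2$ gives
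\[
\|\Lambda^n\gamma-e_n\|_{L^1}+\|\Lambda^{n+1}\gamma-\Lambda e_n\|_{L^1}\leq C\delta^n.
\]
So $\|e_{n+1}-\Lambda e_n\|\leq C\delta^n$. Split $e_n=e_n'+e_n''$ along $\E$ and its $\Lambda$-invariant complement. No eigenvalue of $\Lambda$ has modulus $\delta$. Summing geometric series, we find that $e_n''=O(\delta^n)$, that $\Pi\gamma:=\lim\Lambda^{-n}e_n'$ exists, and that $e_n'=\Lambda^n\Pi\gamma+O(\delta^n)$.

Finally, $\Lambda^n(\varphi e)=(\Lambda^n\varphi)A^{-n}e=\mu(\varphi)\Lambda^ne+O(\delta^n)$ in $L^1$, by \eqref{e:dsh}. So $\Pi(\varphi e)-\mu(\varphi)e$ is an element of $\E$ whose iterates are $O(\delta^n)$, and it must vanish.
\end{proof}

\section{Inverse branches and return weights}\label{s:weights}

Fix finitely many charts, each identified with a neighborhood of the closure of the ball $\B(0,3)\subset\mathbb C^k$, whose unit balls cover $X$. For small $\rho>0$, cover $X$ by finitely many coordinate balls $B(a,\rho)$, with each center $a$ in the unit ball of its chart. We can arrange that the balls $B(a,3\rho)$ have overlap bounded independently of $\rho$. Put
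\[
B_a^j:=B\Big(a,\Big(2+\frac1{j+1}\Big)\rho\Big)\qquad(j\geq0).
\]
Norms of differentials are taken with respect to $\omega$.

\begin{lemma}\label{l:lelong}
Let $l\geq1$, $0\leq j\leq2l$ and $0<s\leq1$. Among the holomorphic inverse branches $g$ of $f^l$ on $B_a^j$, at most $Cl^{4k}s^{-2}\deg_{k-1}(f^l)$ satisfy
\[
g(B_a^{j+1})\cap\Sigma\neq\varnothing\qquad\text{or}\qquad\sup_{B_a^{j+1}}\|Dg\|>s/\rho.
\]
The constant $C$ does not depend on $\rho$.
\end{lemma}

\begin{proof}
Let $e(T,x,t)$ be $t^{2-2k}$ times the Euclidean mass of a positive closed $(1,1)$-current $T$ on $B(x,t)$. By Lelong's theorem it increases with $t$. For $T$ on $X$ we have $\sum_gg^*T\leq(f^l)_*T$ on $B_a^j$. So the masses of the currents $g^*T$ on $B_a^j$ add up to at most $C\rho^{2k-2}\deg_{k-1}(f^l)\|T\|$. Put $t=\rho/(12l^2)$. Then $B(x,t)\subset B_a^j$ for all $x\in B_a^{j+1}$.

Take first $T=\omega-dd^cv_\Sigma$. If $g(x)\in\Sigma$, the Lelong number of $g^*T$ at $x$ is at least $c$, so $e(g^*T,x,t)\geq c$. This bounds the number of branches of the first kind. For the second kind, take $T=\omega$. It suffices to show that
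\[
e(g^*\omega,x,t)\geq c\min(1,t\|Dg(x)\|)^2.
\]
Let $x'$ maximize $(t/2-|x'-x|)\|Dg(x')\|$ on the closure of $B(x,t/2)$. Let $t'$ be the smaller of $(t/2-|x'-x|)/2$ and $c'/\|Dg(x')\|$, with $c'$ a small constant. Then $\|Dg\|\leq2\|Dg(x')\|$ on $B(x',t')$, so $g$ maps this ball into a chart. The submean inequality gives
\[
e(g^*\omega,x',t')\geq c(t'\|Dg(x')\|)^2\geq c\min(1,t\|Dg(x)\|)^2.
\]
The left side is at most $e(g^*\omega,x',t/2)\leq Ce(g^*\omega,x,t)$.
\end{proof}

Let $c_1,c_2\in(0,1)$ be small constants depending only on the atlas, and put $K=c_1/\rho$. We choose $c_1$ so that a holomorphic map on a ball of radius at most $3\rho$ with $\|Dg\|\leq K$ has its image in the ball $\B(0,3/2)$ of some chart.

\begin{definition}[Admissible and lost branches]
We define by induction the \textit{candidates of order $l$} at $a$, which are inverse branches of $f^l$ on $B_a^{2l}$. The only candidate of order $0$ is the identity. A candidate $g$ of order $l$ is \textit{admissible} if
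\[
g(B_a^{2l})\subset U\quad\text{and each lift $g'$ of $g$ satisfies }\|Dg'\|\leq Ke^{-\varepsilon l}\text{ on }B_a^{2l+1}.
\]
In that case its $d$ lifts, restricted to $B_a^{2l+2}$, are candidates of order $l+1$. A candidate which is not admissible is \textit{lost}. A candidate $g$ of order $l\geq1$ is \textit{slow} if $\sup_{B_a^{2l}}\|Dg\|>c_2e^{-\varepsilon l}$.
\end{definition}

For a candidate $g$ of order $l$, write $g_j=f^{l-j}\circ g$. The maps $g_j$ with $j<l$ are admissible. If $l\geq 1$, then $g$ extends to $B_a^{2l-1}$ and satisfies $\|Dg\|\leq Ke^{-\varepsilon(l-1)}$ there. By Lemma \ref{l:lelong} and \eqref{e:deg}, among the candidates of order $l$ at $a$,
\begin{equation}\label{e:lost}
\text{at most $C\delta^l$ are lost and at most $C\rho^{-2}\delta^l$ are slow,}
\end{equation}
with $C$ independent of $\rho$.

A chain $\bx$ \textit{follows} a candidate $g$ of order $p$ at $a$ \textit{from time $i$} if $x_i\in B(a,3\rho/2)$ and $x_{i+p}=g(x_i)$. If such a $g$ is lost, we say that \textit{time $i$ is lost at time $i+p$}. Let $R_l$ be the set of chains of length $l$ for which some time $i$ is lost at time $l$, and every time $i'<i$ is lost at some time at most $l$. The next proposition says that these chains are rare.

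\begin{proposition}\label{p:rare}
If $\rho$ is small enough, then $[\Lambda_{R_l}\varphi]\leq C\theta_1^l[\varphi]$ for all $l\geq0$.
\end{proposition}

\begin{proof}
Let $m$ be a large integer, and let $V$ be the neighborhood of $\Sigma_{m+1}$ given by Lemma \ref{l:norm}(3) for the length $m$. Near the compact set $X\setminus V$, the inverse branches of order at most $m+1$ avoid $\Sigma$ and have bounded derivatives. So we can take $\rho$ so small that no candidate of order at most $m$ at $a$ is lost unless $B(a,3\rho/2)\subset V$.

Let $\bx\in R_l$, and let $i$ be the smallest time which is lost at time $l$. Every earlier time is lost at some time less than $l$. Put $t_0=0$. As long as $t_q<i$, define $t_{q+1}$ as follows. If $x_{t_q}\in V$, put $t_{q+1}=t_q+m$. Otherwise, let $t_{q+1}<l$ be a time at which $t_q$ is lost; then $t_{q+1}>t_q+m$. Let $t_q$ be the last of these times which is at most $i$, and put $p=i-t_q$.

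We claim that if $p\geq m$, then $\bx$ follows a slow candidate of order $p$ from time $t_q$. In this case $x_{t_q}\notin V$ and $r:=t_{q+1}-i\geq1$. From time $t_q$, the chain follows a lost candidate $g$ of order $p+r$ at some center $a$. From time $i$, it follows an admissible candidate $g'$ of order $r$ at some center $a'$, because $i+r<l$. Suppose $g_p$ is not slow. Since $c_2$ is small and $x_i\in B(a',3\rho/2)$, the map $g_p$ sends $B_a^{2p}$ into $B(a',2\rho)$. Then $g=g'\circ g_p$, and the lifts of $g$ are the lifts of $g'$ composed with $g_p$. So $g$ avoids $\Sigma$, and its lifts have derivative at most $c_2Ke^{-\varepsilon(p+r)}$. Hence $g$ is admissible, a contradiction. This proves the claim.

Thus $\bx$ is a concatenation of the following pieces, in this order:
\begin{itemize}
\item some pieces of length at least $m$, each of which either has length $m$ and origin in $V$, or follows a lost candidate;
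\item one piece which is shorter than $m$ or follows a slow candidate;
\item one piece which follows a lost candidate.
\end{itemize}
By Lemma \ref{l:norm} and \eqref{e:lost}, the operator attached to the pieces of the first type and of length $p$ has norm at most $C_2\theta_0^p$, with $C_2$ independent of $m$ and $\rho$. For the last two types the bound is $C\theta_0^p$, with $C$ depending on $m$ and $\rho$. Fix $\theta'\in(\theta_0,\theta_1)$, and choose $m$ so that $C_2\sum_{p\geq m}(\theta_0/\theta')^p\leq1/2$. Summing over all the possible lengths gives $[\Lambda_{R_l}\varphi]\leq C(l+1)^2\theta'^l[\varphi]$.
\end{proof}

We now fix $\rho$, and constants may depend on it. Let $(\chi_a)$ be a smooth partition of unity subordinate to the balls $B(a,\rho)$. For a chain $\bx$ of length $l$, put
\[
w_l(\bx):=\sum\chi_a(x_0),
\]
where the sum is over the $a$ such that $\bx$ follows from time $0$ an admissible candidate of order $l$ at $a$. Put $w_{-1}=1$. A function of chains is also viewed as a function of longer chains, by forgetting the last points. Then $0\leq w_l\leq w_{l-1}$. If $w_l(\bx)<w_{l-1}(\bx)$, then time $0$ is lost at time $l$.

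Fix a smooth real function $\psi$ on $X$; constants may depend on it too. Define $h_{-1}=0$ and
\[
h_l(\bx):=\sum_{j=0}^l\psi(x_j)\prod_{i=0}^j\big(1-w_{l-i}(\sigma^i\bx)\big).
\]
Writing $\psi$ for $\psi(x_0)$, we have $h_l=(1-w_l)(\psi+h_{l-1}\circ\sigma)$. The \textit{return weight} is
\begin{equation}\label{e:kac}
W_l:=w_l\,(\psi+h_{l-1}\circ\sigma)=\psi+h_{l-1}\circ\sigma-h_l.
\end{equation}
The first expression shows that $W_l$ lives on admissible branches. The second shows that it differs from $\psi$ by almost a coboundary.

Put $r_l=h_l-h_{l-1}$. It is a combination of the $\psi(x_j)$ with coefficients in $[0,1]$. If the coefficient of $\psi(x_j)$ is nonzero, then all the times $i\leq j$ are lost by time $l$, and one of them is lost at time $l$. Hence
\begin{equation}\label{e:r}
|r_l|\leq C(l+1)\mathbf 1_{R_l}.
\end{equation}
Finally, put $s_0=W_0$ and $s_l=W_l-W_{l-1}=r_{l-1}\circ\sigma-r_l$ for $l\geq1$.

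If $s_l(\bx)\neq0$, then $w_{l-1}(\bx)\neq0$. So $x_0\in B(a,\rho)$ and $x_l=g(x_0)$ for some candidate $g$ of order $l$ at some center $a$. Let $\mathcal C_l$ be the set of all pairs $(a,g)$ which are related in this way to a chain with $s_l\neq0$. For a candidate $g$ at $a$ and $v\in\V$, put
\[
M(g,v):=\int_{B(a,7\rho/4)}v\circ g.
\]

\begin{lemma}\label{l:sumM}
For all $v\in\V$, we have $\sum_{(a,g)\in\mathcal C_l}M(g,v)^\beta\leq C\theta_1^l$.
\end{lemma}

\begin{proof}
We may assume $l\geq1$. Let $(a,g)\in\mathcal C_l$ come from a chain $\bx$. Then $r_l(\bx)\neq0$ or $r_{l-1}(\sigma\bx)\neq0$. The losses responsible for this occur with $x_i$ in balls $B(a',\rho)$, whereas $R_l$ was defined with the larger balls $B(a',3\rho/2)$. All the $g_i$ have bounded derivatives. So there is a ball $B'\subset B(a,3\rho/2)$ centered at $x_0$, of radius depending only on $\rho$, such that $(g_0(x),\dots,g_l(x))$ lies in $R_l\cup\sigma^{-1}R_{l-1}$ for almost every $x\in B'$.

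On $B(a,2\rho)$ we have $v\circ g\geq1$ and $dd^c(v\circ g)\leq C\omega$. The weak Harnack inequality for positive superharmonic functions gives $M(g,v)\leq Cv(g(x))$ for $x\in B'$. Therefore the sum in the statement is at most
\[
C\int_X(\Lambda_{R_l}+\Lambda\Lambda_{R_{l-1}})(v^\beta)\,\omega^k.
\]
We conclude by Proposition \ref{p:rare} and Lemma \ref{l:norm}(1).
\end{proof}

The image of a branch may be extremely thin. The next lemma shows that the error terms in \eqref{e:dsh} and Lemma \ref{l:Pi} can nevertheless be pulled back by it.

\begin{lemma}\label{l:pull}
Let $\varphi$ be a smooth function and $\gamma$ a smooth $(1,0)$-form, with $\|\varphi\|_{\mathcal C^2}\leq1$ and $\|\gamma\|_{\mathcal C^1}\leq1$. Put $\varphi_j=\Lambda^j\varphi-d^j\mu(\varphi)$ and $\gamma_j=\Lambda^j\gamma-\Lambda^j\Pi\gamma$. For each $j$ there is $v\in\V$ such that, for every candidate $g$ of any order $l$ at any center $a$,
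\[
\int_{B(a,\rho)}\big(|\varphi_j\circ g|+|g^*\gamma_j|\big)\leq C\sqrt{l+1}\,\theta_0^j\,M(g,v)^\beta.
\]
\end{lemma}

\begin{proof}
We may treat the two terms separately and average the resulting functions $v$. By \eqref{e:dsh}, $|\varphi_j|\leq C\min(d^j,\delta^jv)\leq C\theta_0^jv^\beta$. H\"older's inequality settles the first term.

Put $\gamma'=\delta^{-j}\gamma_j$ and $T=\delta^{-j}T_j$. Since $T$ has bounded mass, there is $v\in\V$ such that in every chart $T=dd^cu$ with $-Cv\leq u\leq0$. Write $B=B(a,\rho)$ and $M=M(g,v)\geq c$. We work in a chart whose ball $\B(0,3/2)$ contains $g(B(a,2\rho))$. The mass of $g^*T$ on $B$ is at most $C\int_{B(a,7\rho/4)}|u\circ g|\leq CM$. So the first inequality in \eqref{e:CS} gives
\[
\int_B|g^*\gamma'|\leq C(d/\delta)^{j/2}M^{1/2}.
\]
It is enough to prove also that
\begin{equation}\label{e:goal}
\int_B|g^*\gamma'|\leq C\sqrt{l+1}\,M.
\end{equation}
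Indeed, the lemma follows by multiplying the two bounds raised to the powers $2-2\beta$ and $2\beta-1$.

We first bound the Jacobian of $g$ from below. The function $\log(f^*\omega^k/\omega^k)$ is dsh, so it is at most $Cv_1$ for some $v_1\in\V$. Hence
\[
\log|\operatorname{Jac}g|\geq-C\Big(1+\sum_{i=1}^lv_1\circ g_i\Big),\qquad\int_{B(a,2\rho)} v_1\circ g_i\leq C\int_X\Lambda^iv_1\,\omega^k\leq Cd^i.
\]
The function $\log|\operatorname{Jac}g|$ is pluriharmonic and bounded above. By Harnack's inequality, $|\operatorname{Jac}g|\geq e^{-J}$ on $B$, with $J=Cd^l\geq2$.

For $z\in\B(0,3/2)$ and a constant vector $\xi$, apply the Cauchy--Pompeiu formula with a radial cutoff to the function $\gamma'(\xi)$ on the complex lines through $z$, and average over these lines. Using $\|\gamma'\|_{L^1}\leq C$ and the second inequality in \eqref{e:CS}, we get
\[
|\gamma'_z(\xi)|\leq C|\xi|+C\int_{|y|<1/2}T_{z+y}(y)^{1/2}\,T_{z+y}(\xi)^{1/2}\,\frac{dy}{|y|^{2k}}.
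\]
For $i\geq2$, let $S_i=\{2^{-i}\leq|y|<2^{1-i}\}$ and define
\[
\nu_i(z)=\int_{S_i}T_{z+y}(y)\frac{dy}{|y|^{2k}},\qquad u_i(z)=\int_{S_i}u(z+y)\frac{dy}{|y|^{2k}}.
\]
The Cauchy--Schwarz inequality on each $S_i$ gives
\[
|\gamma'_z(\xi)|\leq C|\xi|+C\sum_{i\geq2}\nu_i(z)^{1/2}\,(dd^cu_i)_z(\xi)^{1/2}.
\]
The function $u_i$ is psh and $Cu\leq u_i\leq0$. So $dd^c(u_i\circ g)$ has mass at most $CM$ on $B$, and
\[
\int_B|g^*\gamma'|\leq C+CM^{1/2}\sum_{i\geq2}\Big(\int_B\nu_i\circ g\Big)^{1/2}.
\]
Jensen's formula, averaged over the lines through $z$, gives $\sum_ii\,\nu_i(z)\leq C|u(z)|$. By Cauchy--Schwarz, the terms with $i\leq2J$ in the last sum add up to at most $C(M\log J)^{1/2}$. On the other hand, $\int_{\B(0,3/2)}\nu_i\leq C4^{-i}$ and $g$ is injective, so $\int_B\nu_i\circ g\leq Ce^{2J}4^{-i}$. The terms with $i>2J$ therefore add up to at most $C$. Since $\log J\leq C(l+1)$, this proves \eqref{e:goal}.
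\end{proof}

For an admissible $g$ of order $n$ at $a$, put $F_g=\chi_a\cdot(\psi+h_{n-1}\circ\sigma)(g_0,\dots,g_n)$. By Cauchy's estimates, all the derivatives of the $g_i$ are bounded on $B(a,3\rho/2)$. Along the branch, each factor $w_{n-i}\circ\sigma^i$ is locally a sum of boundedly many functions $\chi_{a'}\circ g_i$. So $F_g$ is smooth, it has compact support in $B(a,\rho)$, and
\begin{equation}\label{e:smooth}
\|F_g\|_{\mathcal C^N}\leq C_Nn^{N+1}\qquad(n\geq1,\ N\geq0).
\end{equation}
On functions and forms, define
\[
\W_n:=\sum_{(a,g)}F_g\,g^*,\qquad\Psi:=d^{-n}\W_n1,
\]
where $g$ runs over the admissible candidates of order $n$. Thus $\W_n$ is the sum over chains with the weight $W_n$. There are at most $Cd^n$ pairs $(a,g)$, so $\Psi$ also satisfies \eqref{e:smooth}.

\begin{proposition}\label{p:rank}
For smooth functions $\varphi$ and smooth $(1,0)$-forms $\gamma$, we have
\begin{align*}
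\|\W_n\varphi-d^n\mu(\varphi)\Psi\|_{L^1}&\leq Cn^3\theta_1^n\|\varphi\|_{\mathcal C^2},\\
\|\W_n\gamma-d^n\Psi A^{-n}\Pi\gamma\|_{L^1}&\leq Cn^3\theta_1^n\|\gamma\|_{\mathcal C^1}.
\end{align*}
Moreover, $|\mu(\Psi)-\mu(\psi)|\leq Cn(\theta_1/d)^n$.
\end{proposition}

\begin{proof}
Let $\mathcal S_l$ be the sum over chains of length $l$ with the weight $s_l$. Since $W_n=\sum_{l\leq n}s_l$, we have $\W_n=\sum_{l\leq n}\mathcal S_l\Lambda^{n-l}$. Also $\W_n\Pi\gamma=d^n\Psi A^{-n}\Pi\gamma$. So the two differences in the statement equal $\sum_l\mathcal S_l\varphi_{n-l}$ and $\sum_l\mathcal S_l\gamma_{n-l}$. Normalize $\varphi$ and $\gamma$ as in Lemma \ref{l:pull}. By \eqref{e:r} and Lemmas \ref{l:sumM} and \ref{l:pull},
\[
\|\mathcal S_l\gamma_{n-l}\|_{L^1}\leq C(l+1)\sum_{(a,g)\in\mathcal C_l}\int_{B(a,\rho)}|g^*\gamma_{n-l}|\leq C(l+1)^{3/2}\theta_1^n.
\]
The same holds for $\varphi$, and the two estimates follow.

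Let $H(x)$ be the sum of $h_{n-1}$ over the chains of length $n-1$ with origin $x$. By \eqref{e:kac},
\[
\W_n1(x)=d^n\psi(x)+\Lambda H(x)-dH(x)-\sum_{x_0=x}r_n(\bx).
\]
The function $\Lambda H-dH$ has $\mu$-integral zero. By \eqref{e:r} and Proposition \ref{p:rare}, the last sum is at most $Cn\theta_1^nv^\beta$ in absolute value, for some $v\in\V$. This gives the last assertion.
\end{proof}

\section{Proofs of Theorems \ref{t:main1}, \ref{t:main2} and Corollary \ref{c:swz}}\label{s:proofs}

We evaluate the weighted count of repelling points in Subsection \ref{sub:lower}, bound the number of all isolated periodic points in Subsection \ref{sub:upper}, and combine the two in Subsection \ref{sub:end}.

\subsection{Lower bound}\label{sub:lower}

A point $x$ of period $n$ with orbit in $U$ defines the chain $\widehat x=(x,f^{n-1}(x),\dots,f(x),x)$. Let $Q_n$ be the set of those $x$ whose orbit contains a point $y$ with $w_n(\widehat y)\neq0$. This set is permuted by $f$. For $n$ large, admissible branches of order $n$ are strong contractions, so $Q_n$ is a finite set of repelling points whose orbits avoid $Y$. Summing \eqref{e:kac} over $Q_n$, we get
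\begin{equation}\label{e:S}
S_n(\psi):=\sum_{(a,g)}\ \sum_{g(x)=x}F_g(x)=\sum_{x\in Q_n}W_n(\widehat x)=\sum_{x\in Q_n}\big(\psi(x)-r_n(\widehat x)\big).
\end{equation}
For $\psi=1$ we have $r_n\geq0$, and therefore $\#Q_n\geq S_n(1)$.

\begin{proposition}\label{p:trace}
We have $S_n(\psi)=L_n\,\mu(\psi)+O(\theta^n)$.
\end{proposition}

\begin{proof}
Choose $\eta_0<1$ with $\eta_0^{-2k-2}\theta_1<\theta$, then $N$ with $d\eta_0^N<1$, and put $\eta=\eta_0^n$. Let $\varrho$ be a smooth even real function with compact support in $\mathbb C^k$, with integral $1$ and vanishing moments of orders $1,\dots,N-1$. Put $\varrho_\eta=\eta^{-2k}\varrho(\cdot/\eta)$. Take a partition of unity subordinate to the unit balls of the charts. Let $\kappa$ be one of its members, and let $z=(z_1,\dots,z_k)$ be the corresponding coordinates. We regard $\varphi_x(z):=\varrho_\eta(x-z)$ as a function on $X$.

For an admissible $g$ of order $n$, we claim that
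\begin{equation}\label{e:moll}
\sum_{g(x)=x}\kappa F_g(x)=\int\kappa F_g(x)\,\varphi_x(g(x))\,|\det(1-Dg(x))|^2dx+O(\eta^Nn^{N+1}).
\end{equation}
The sum and the integral both vanish unless the image of $g$, which is exponentially small, comes close to the support of $\kappa F_g$. In that case $x\mapsto y=x-g(x)$ is an exponentially small perturbation of a translation. In the variable $y$, the integral is the pairing of $\varrho_\eta$ with a smooth function satisfying \eqref{e:smooth}. The value of this function at $0$ is the left side of \eqref{e:moll}. The claim follows from Taylor's formula.

The errors in \eqref{e:moll} add up to $O(1)$. Next,
\[
|\det(1-Dg)|^2=1-2\re\tr Dg+O(\|Dg\|^2),\qquad\sum_{(a,g)}\int_{B(a,\rho)}\|Dg\|^2\leq C\|T_n\|\leq C\delta^n.
\]
So the quadratic terms contribute $O(n\eta^{-2k}\delta^n)=O(\theta^n)$. Up to $O(\theta^n)$, the contribution of $\kappa$ to $S_n(\psi)$ is then
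\begin{equation}\label{e:two}
\int\kappa(x)\Big[(\W_n\varphi_x)(x)-2\re\sum_{p=1}^k\big(\W_n(\varphi_x\,dz_p)\big)_x(\partial_{z_p})\Big]dx.
\end{equation}

Let $\widetilde\kappa$ be a cutoff in the chart, equal to $1$ on $\B(0,3/2)$. For $x$ in the support of $\kappa$, Fourier inversion gives
\[
\varphi_x(z)=\int_{\mathbb R^{2k}}\widehat\varrho(\eta\xi)\,e^{i\xi\cdot x}\,\widetilde\kappa(z)e^{-i\xi\cdot z}\,d\xi,\qquad\int|\widehat\varrho(\eta\xi)|(1+|\xi|)^2d\xi\leq C\eta^{-2k-2}.
\]
Apply Proposition \ref{p:rank} for each $\xi$. We may thus replace $\W_n$ in \eqref{e:two} by its finite rank approximation, with an error $O(\eta^{-2k-2}n^3\theta_1^n)=O(\theta^n)$.

Write $\Pi=\sum_i\ell_i(\cdot)e_i$ in a basis $(e_i)$ of $\E$. After this replacement, \eqref{e:two} becomes
\[
d^n\mu\big((\kappa\Psi)*\varrho_\eta\big)-2d^n\re\sum_i\ell_i\big((\kappa\Psi A^{-n}e_i)*\varrho_\eta\big),
\]
where forms are convolved coefficientwise. By \eqref{e:smooth}, removing the convolutions changes the arguments by $O(\eta^Nn^{N+2})$ in $\mathcal C^1$ norm, hence the whole expression by $O(1)$. Now sum over $\kappa$. By Lemma \ref{l:Pi}, $\sum_i\ell_i(\Psi A^{-n}e_i)=\mu(\Psi)\tr(A^{-n}|_\E)$, so
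\[
S_n(\psi)=d^n\big(1-2\re\tr(A^{-n}|_\E)\big)\mu(\Psi)+O(\theta^n).
\]
The eigenvalues outside $\E$ contribute $O(\delta^n)$ to $d^n\tr A^{-n}$. We conclude by \eqref{e:Ln} and the last assertion of Proposition \ref{p:rank}.
\end{proof}

\subsection{Upper bound}\label{sub:upper}

Let $\omega_1,\omega_2$ be the pullbacks of $\omega$ to $X\times X$ from the two factors, and $\omega'=\omega_1+\omega_2$. By \eqref{e:deg},
\begin{equation}\label{e:source}
\int_{\Gamma_n}\omega_1\wedge\omega'^{\,k-1}\leq C\delta^n.
\end{equation}
Let $\Phi$ be a composition of blowups of $X\times X$ with smooth centers. Its source carries a K\"ahler form $\widehat\omega$ whose class is a multiple of $\Phi^*\{\omega'\}$ minus an effective exceptional divisor. Let $V\subset X\times X$ be irreducible of dimension $p$ and not contained in the images of the centers, and let $\widehat V$ be its strict transform. Replacing the factors $\widehat\omega$ one at a time, we obtain
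\begin{equation}\label{e:strict}
\int_{\widehat V}\widehat\omega^p\leq C\int_V\omega'^{\,p},\qquad\int_{\widehat V}\Phi^*\omega_1\wedge\widehat\omega^{p-1}\leq C\int_V\omega_1\wedge\omega'^{\,p-1}.
\end{equation}

\begin{proposition}\label{p:upper}
We have $\#\widetilde\IP_n(f)\leq L_n+O(\delta^n)$.
\end{proposition}

\begin{proof}
The intersection number $\{\Gamma_n\}\cdot\{\Delta\}$ is the alternating sum of the traces of $(f^n)_*$ on the groups $H^{p,q}(X)$. By the Cauchy--Schwarz inequality on $\Gamma_n$, the trace on $H^{p,q}$ is at most $C(\deg_{k-p}(f^n)\deg_{k-q}(f^n))^{1/2}$ in absolute value. When $p+q\geq2$ this is $O(\delta^n)$, because $d_kd_{k-2}\leq d_{k-1}^2$. Hence $\{\Gamma_n\}\cdot\{\Delta\}=L_n+O(\delta^n)$ by \eqref{e:Ln}. This settles the case $k=1$, so assume $k\geq2$.

Let $\Phi$ be the blowup of $\Delta$, with exceptional divisor $E=\mathbb P(TX)$ and projection $\varpi\colon E\to X$. Let $Q=\varpi^*TX/\mathcal O_E(-1)$. The intersection of $\widehat\Gamma_n$ with $E$ is an effective cycle $\sum m_iZ_i$ of dimension $k-1$. The blowup formula \cite[\S6.7]{Ful} states that $\Phi^*\{\Delta\}$ is the pushforward of $c_{k-1}(Q)$ from $E$. Thus
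\[
\{\Gamma_n\}\cdot\{\Delta\}=\sum_im_i\int_{Z_i}c_{k-1}(Q).
\]
Over an isolated point of $\Gamma_n\cap\Delta$, the cycle is the fiber of $\varpi$ taken with the intersection multiplicity \cite[\S\S4.3, 7.1]{Ful}. The integral of $c_{k-1}(Q)$ on a fiber is $1$.

Take a K\"ahler form $\Omega$ on $E$ in the class $c_1(\mathcal O_E(1))+C\varpi^*\{\omega\}$. Then $c_{k-1}(Q)$ is represented by $\Omega^{k-1}+\sum_{j\geq1}\varpi^*\vartheta_j\wedge\Omega^{k-1-j}$, where the $\vartheta_j$ are smooth real $(j,j)$-forms on $X$. On each $Z_i$ this is at least $-C\varpi^*\omega\wedge\Omega^{k-2}$. So the remaining components contribute at least
\[
-C\,\{\widehat\Gamma_n\}\cdot\{E\}\cdot\{\Phi^*\omega_1\wedge\widehat\omega^{k-2}\}\geq-C\int_{\widehat\Gamma_n}\Phi^*\omega_1\wedge\widehat\omega^{k-1}\geq-C\delta^n,
\]
by \eqref{e:strict} and \eqref{e:source}. The proposition follows.
\end{proof}

The next lemma handles the singular locus of a Fujiki variety. It can also be derived from the general B\'ezout inequality of \cite[Theorem 2.1]{BDG}.

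\begin{lemma}\label{l:bezout}
Let $D\subset X$ be a hypersurface and $F\subset X\times X$ a proper analytic subset. Then $\Gamma_n\cap(D\times X)\cap F$ has $O(\delta^n)$ connected components.
\end{lemma}

\begin{proof}
The set $\Gamma_n\cap(D\times X)$ has pure dimension $k-1$, and its volume is $O(\delta^n)$ by \eqref{e:source}. It is enough to show that, for each of its irreducible components $V$, the set $V\cap F$ has at most $C\operatorname{vol}(V)$ connected components. Recall that the volumes of analytic subsets of a compact K\"ahler manifold are bounded below. This settles the cases $V\subset F$ and $k=1$. Otherwise, choose $\Phi$, independently of $n$ and with centers over $F$, so that $\widehat F=\Phi^{-1}(F)$ is a hypersurface. Then $V\cap F=\Phi(\widehat V\cap\widehat F)$. The number of irreducible components of $\widehat V\cap\widehat F$ is at most $C\{\widehat V\}\cdot\{\widehat F\}\cdot\{\widehat\omega\}^{k-2}\leq C\int_{\widehat V}\widehat\omega^{k-1}$, and \eqref{e:strict} applies.
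\end{proof}

\subsection{Proofs of the statements}\label{sub:end}

\begin{proof}[Proof of Theorems \ref{t:main1} and \ref{t:main2}]
Assertions (1) and (2) of Theorem \ref{t:main1} follow from Lemma \ref{l:alpha}.

Suppose first that $X$ is a compact K\"ahler manifold. Write $r_n^1$ for the function $r_n$ attached to $\psi=1$. By \eqref{e:S} and Propositions \ref{p:trace} and \ref{p:upper},
\[
L_n-C\theta^n\leq\#Q_n-\sum_{x\in Q_n}r_n^1(\widehat x)\leq\#Q_n\leq\#\widetilde\IP_n(f)\leq L_n+C\delta^n.
\]
Hence $\#\widetilde\IP_n(f)-\#Q_n$ and $\sum_{Q_n}r_n^1(\widehat x)$ are both $O(\theta^n)$. For a general $\psi$ we have $|r_n|\leq\|\psi\|_\infty r_n^1$. So \eqref{e:S} and Proposition \ref{p:trace} give
\begin{equation}\label{e:final}
\sum_{x\in Q_n}\psi(x)=L_n\,\mu(\psi)+O(\theta^n).
\end{equation}
Since $Q_n\subset\IP_n^0(X\setminus Y,f)\subset\widetilde\IP_n(f)$ and $Q_n$ consists of repelling points, both theorems follow in this case.

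Now let $X$ be a Fujiki variety. Choose a proper analytic set $Z\supset Y\cup X_{\rm sing}$ and a K\"ahler model $\pi\colon\widetilde X\to X$ such that $\pi$ is an isomorphism over $X\setminus Z$ and $D=\pi^{-1}(Z)$ is a hypersurface. Apply the above to $\widetilde f$, with $D$ in the role of $Y$. Then $\pi$ maps $Q_n$ injectively to repelling smooth points of $P_n=\IP_n^0(X\setminus Y,f)$. The points of $P_n\setminus Z$ lift to isolated periodic points of $\widetilde f$, so there are at most $L_n+C\delta^n$ of them.

It remains to count $P_n\cap Z$. Let $\widetilde\Gamma_n$ be the graph of $\widetilde f^n$, and let $F=\{(y,y'):\pi(y)=\pi(y')\}$. The map $\pi\times\pi$ sends $\widetilde\Gamma_n\cap(D\times\widetilde X)\cap F$ into $\Gamma_n\cap\Delta$. Its image contains $(x,x)$ for each $x\in P_n\cap Z$. These points are isolated in $\Gamma_n\cap\Delta$, so they come from distinct connected components. Lemma \ref{l:bezout} gives $\#(P_n\cap Z)=O(\delta^n)$.

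Therefore $\#Q_n\leq\#P_n\leq L_n+O(\delta^n)$, which proves Theorem \ref{t:main1}. Theorem \ref{t:main2} follows from \eqref{e:final} applied to $\psi\circ\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:swz}]
It is shown in the proof of \cite[Corollary 1.3]{DZ} that $d_p=q^p$ for all $p$ and that all the periodic points of $f$ are isolated. The formula is then Theorem \ref{t:main1} with $Y=\varnothing$ and $\theta(f)=q^{k-1}$. We know that $|\lambda_j|^2\geq d_k/d_{k-1}=q$. Conversely, let $e$ be an eigenform for $\lambda_j$ on a K\"ahler model. Pulling back the inequality $i\,e\wedge\overline e\leq C\omega$ by $\widetilde f^n$ gives $|\lambda_j|^{2n}\leq C\deg_1(\widetilde f^n)$. Hence $|\lambda_j|^2\leq d_1=q$.
\end{proof}

\end{document}
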